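\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,enumerate,hyperref}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper, twoside=false, vmargin={3cm,3cm}, includehead]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}

\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Localization for Hardy field potentials]{Localization for Schr\"odinger operators with Hardy field potentials}
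\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study discrete Schr\"odinger operators on the half line with the pseudo-random potentials $\lambda n^{-\gamma}\cos(2\pi\alpha n^\rho)$, where $\rho>1$ is not an integer. For $\gamma=0$ and all non-zero $\lambda,\alpha$, we show that the Lyapunov exponent exists and is positive at almost every energy, and that Anderson localization holds for almost every boundary condition. This confirms, on the half line, a prediction of Griniasty, Fishman, and Thouless. For $\rho>2$ and almost every $\alpha$, we show that the spectrum remains pure point for all $\gamma<\frac12$, and this threshold is sharp. The proofs use the unipotent Furstenberg systems that model Hardy field sequences.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
A one-dimensional Schr\"odinger operator with a non-trivial i.i.d.\ potential has pure point spectrum, however weak the disorder is. The quasi-periodic potential $\lambda\cos(2\pi\alpha n)$, in contrast, has absolutely continuous spectrum when $|\lambda|<2$. In order to understand how much randomness localization requires, Griniasty and Fishman \cite{GF88} considered the deterministic potentials
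\begin{equation}\label{E:GF}
V(n):=\lambda\cos(2\pi\alpha n^\rho),\qquad n\in\N.
\end{equation}
Their work, together with that of Thouless \cite{Th88} (see also \cite{BF92}), predicts localization at every coupling $\lambda\neq0$ when $\rho>1$ is not an integer. There is a related question for decaying potentials. An i.i.d.\ potential multiplied by $n^{-\gamma}$ produces pure point spectrum for all $\gamma<\frac12$ \cite{DSS85,KLS98}, and one would like to know whether \eqref{E:GF} is random enough to do the same.

Several partial results are known. Last and Simon \cite{LS99} ruled out absolutely continuous spectrum for $|\lambda|>2$, and Bourgain \cite{Bo00} obtained positive Lyapunov exponents for most energies at weak coupling. The closest work is due to Kr\"uger. In \cite{Kr10} he expressed the density of states and, at almost every energy, the \emph{upper} Lyapunov exponent as averages over skew-shifts. In \cite{Kr11} he proved that $n^{-\gamma}\cos(2\pi n^\rho)$ gives pure point spectrum for almost every boundary condition when $1<\rho<2$ and $0<\gamma<1-\frac\rho2$. This last range is empty for $\rho>2$, which is where the potential is expected to be most random. To our knowledge, localization for \eqref{E:GF} at all couplings has remained open, and the threshold $\gamma=\frac12$ has not been reached for any $\rho$.

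In this article we prove localization for \eqref{E:GF} for all non-integer $\rho>1$ and all non-zero $\lambda,\alpha$ (Theorem~\ref{T:Main}). We also reach the threshold $\gamma=\frac12$ for almost every $\alpha$ (Theorem~\ref{T:Decay}). As is customary on the half line, both statements hold for almost every boundary condition.

Our starting point is the observation of Frantzikinakis \cite{Fr22} that sequences such as $(n^{\frac32})$ are modeled statistically by a non-ergodic unipotent system, in which the frequency is a uniformly distributed invariant parameter. This has two consequences for us. First, as the frequency varies, the gaps of the almost Mathieu operator sweep across almost every energy, and this forces the Lyapunov exponent to be positive. Second, the correlations of the model vanish unless certain power sums vanish, so its low moments resemble those of an independent sequence. When the coupling tends to zero, we combine such moment bounds with a sum rule in order to produce growing solutions.

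\subsection{Definitions and notation}
We write $e(t):=e^{2\pi it}$, $\T:=\R/\Z$, and $x_+:=\max\{x,0\}$. With $|S|$ we denote the Lebesgue measure of a set of reals or the cardinality of a set of integers. The notation $a\prec b$ means that $a(t)/b(t)\to0$ as $t\to+\infty$. The notation $a\ll b$, or $a=O(b)$, means that $|a|\leq C|b|$ for some constant $C$.

For a bounded potential $V\colon\N\to\R$ and $\beta\in\R$, we let $H_\beta$ act on $\ell^2(\N)$ by
$$
(H_\beta\psi)(n):=\psi(n+1)+\psi(n-1)+V(n)\psi(n),\qquad \psi(0):=\beta\psi(1).
$$
For an interval of integers $I=[m,n]$ and $E\in\R$, the \emph{transfer matrix} is
$$
T_I:=\begin{pmatrix}E-V(n)&-1\\1&0\end{pmatrix}\cdots\begin{pmatrix}E-V(m)&-1\\1&0\end{pmatrix},
$$
and we let $T_n:=T_{[1,n]}$. With $H_I$ we denote the restriction of the operator to $I$ with Dirichlet boundary conditions.

For $d\in\N$ and $y=(y_0,\ldots,y_d)\in\T^{d+1}$ we let
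$$
S(y):=(y_0,y_1+y_0,\ldots,y_d+y_{d-1}),\qquad P_y(n):=\sum_{i=0}^d\binom ni y_{d-i}.
$$
Thus $P_y(n)$ is the last coordinate of $S^ny$. If $T_n^y$ are the transfer matrices of the potential $\lambda\cos(2\pi P_y(n))$, we define
\begin{equation}\label{E:L}
L(E):=\lim_{n\to\infty}\frac1n\int_{\T^{d+1}}\log\norm{T_n^y}\,dy.
\end{equation}
The limit exists by subadditivity.

\subsection{Results about non-decaying potentials}
Our first result covers \eqref{E:GF} and, more generally, phases that belong to a Hardy field (see Section~\ref{S:Hardy}).

\begin{theorem}\label{T:Main}
Let $a\colon\R_+\to\R$ be a Hardy field function with $t^{d+\varepsilon}\prec a(t)\prec t^{d+1-\varepsilon}$ for some $d\in\N$ and $\varepsilon>0$. Let $\lambda\neq0$ and $V(n):=\lambda\cos(2\pi a(n))$, $n\in\N$.
\begin{enumerate}[(i)]
\item For almost every $E\in\R$ we have
$$
\lim_{n\to\infty}\frac1n\log\norm{T_n}=L(E)>0.
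$$
\item For almost every $\beta\in\R$ the operator $H_\beta$ has pure point spectrum, and each of its eigenfunctions $\psi$, with eigenvalue $E$, satisfies
$$
\lim_{n\to\infty}\frac1n\log\big(|\psi(n)|+|\psi(n+1)|\big)=-L(E)<0.
$$
\end{enumerate}
\end{theorem}

\begin{remarks}
$\bullet$ The restriction $d\geq1$ is needed. For $0<\rho<1$ and $|\lambda|<2$, the potential \eqref{E:GF} has absolutely continuous spectrum \cite{St94}.

$\bullet$ Part~(ii) cannot hold for all $\beta$, since a generic boundary condition has no eigenvalues in the essential spectrum \cite{DMS94,Go94}.

$\bullet$ The idea of combining barriers with an average over boundary conditions goes back to \cite{KMP90,St97}. When $1<\rho<2$ the barriers are long, and pure point spectrum is in the spirit of these works and of \cite{Kr11}. In our argument we only need barriers of each fixed length to occur with positive density.
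\end{remarks}

\subsection{Results about decaying potentials}

\begin{theorem}\label{T:Decay}
Let $\rho>1$ be a non-integer, $\lambda\neq0$, $\theta\in\R$, $0<\gamma<\frac12$, and
$$
V(n):=\lambda n^{-\gamma}\cos\big(2\pi(\alpha n^\rho+\theta)\big),\qquad n\in\N.
$$
Then for almost every $\beta\in\R$ the operator $H_\beta$ has pure point spectrum, and its eigenfunctions decay faster than every power of $n$, in each of the following cases:
\begin{enumerate}[(i)]
\item for almost every $\alpha\in\R$, provided that $\gamma>1-\frac\rho2$ (which is automatic if $\rho>2$);
\item for every $\alpha\neq0$, provided that $\rho>2$ and $\gamma<\gamma_0$, where $\gamma_0>0$ depends only on $\rho$.
\end{enumerate}
\end{theorem}

\begin{remarks}
$\bullet$ The exponent $\frac12$ is optimal. If $\gamma>\frac12$, then $V\in\ell^2(\N)$ and the absolutely continuous spectrum is $[-2,2]$ \cite{DK99,KS03}.

$\bullet$ Since the absolutely continuous spectrum does not depend on $\beta$, in both theorems it is empty for \emph{every} $\beta$.

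$\bullet$ For $1<\rho<2$, the range of $\gamma$ in Part~(i) starts exactly where the range treated in \cite{Kr11} ends.
\end{remarks}

\subsection{Open problems}
It would be interesting to replace the average over the boundary condition by an average over the parameters of the potential.

\begin{problem}
Let $\rho>1$ be a non-integer and $\lambda\neq0$. Show that for almost every $(\alpha,\theta)$ the operator $H_0$ with potential $\lambda\cos(2\pi(\alpha n^\rho+\theta))$ has pure point spectrum.
\end{problem}

Our method gives nothing here, nor does it apply to the skew-shift potential $\lambda\cos(2\pi\alpha n^2)$ at weak coupling, whose frequency does not vary. For recent work on quadratic phases see \cite{DS26,SW26}.

\begin{problem}
Does Part~(i) of Theorem~\ref{T:Decay} hold for every $\alpha\neq0$? What is the spectral type when $\gamma=\frac12$ or $\gamma=1-\frac\rho2$?
\end{problem}

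For the first question it would suffice to prove, for fixed $\alpha$, the moment bounds of Lemma~\ref{L:moments}. This requires square root cancellation on average in long Weyl sums.

\section{Background in spectral theory}

We refer to \cite{DF22} for the standard facts that we use: the Thouless formula, the Combes--Thomas estimate, uniform hyperbolicity, and gap labeling.

\subsection{Products of transfer matrices}
The next lemma shows that, for most energies, there is little cancellation when two transfer matrices are multiplied.

\begin{lemma}\label{L:junction}
Let $R>0$ and $|V|\leq R$. For all adjacent finite intervals $I,J$ and all $u\geq1$ we have
$$
\big|\{E\in[-R,R]\colon \norm{T_I}\norm{T_J}>u\norm{T_{I\cup J}}\}\big|\ll u^{-1/5},
$$
where the implicit constant depends only on $R$. In particular,
\begin{equation}\label{E:junction}
\int_{-R}^R\big(\log\norm{T_I}+\log\norm{T_J}-\log\norm{T_{I\cup J}}\big)\,dE\ll1.
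\end{equation}
\end{lemma}

\begin{proof}
Let $\chi_I:=\det(E-H_I)$. With the usual conventions for degenerate intervals, the entries of $T_{[m,n]}$ are, up to sign, $\chi_{[m,n]}$, $\chi_{[m+1,n]}$, $\chi_{[m,n-1]}$, and $\chi_{[m+1,n-1]}$. By Cramer's rule,
$$
\frac{\chi_{[m,j-1]}\,\chi_{[j+1,n]}}{\chi_{[m,n]}}=\langle\delta_j,(E-H_{[m,n]})^{-1}\delta_j\rangle,\qquad m\leq j\leq n.
$$
The right hand side is the Cauchy transform of a probability measure. By Boole's identity its modulus exceeds $v\geq 1$ on a set of measure $2/v$. Applying this three times, we get $\norm{T_K}\leq4v^2|\chi_K|$ outside a set of measure $O(1/v)$, for any given interval $K$.

Suppose that $I$ precedes $J$, and let $I^-$ be $I$ with its last point removed. One more application gives $|\chi_{I^-}\chi_J|\leq v|\chi_{I\cup J}|$ outside a set of measure $2/v$. Since $\norm{T_I}\ll\norm{T_{I^-}}$, we deduce that $\norm{T_I}\norm{T_J}\ll v^5\norm{T_{I\cup J}}$ outside a set of measure $O(1/v)$. This proves the first claim, and the second follows by integration.
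\end{proof}

Applying the lemma twice with $u:=n^{20}$ and using the Borel--Cantelli lemma, we get that for almost every $E$ and all large enough $n$
\begin{equation}\label{E:monotone}
\norm{T_J}\leq n^{40}\norm{T_n}\quad\text{for every interval }J\subset[1,n].
\end{equation}

\subsection{A criterion for localization}
The following is a variant of arguments in \cite{SW86} and \cite[Section~8]{LS99}.

\begin{lemma}\label{L:criterion}
Let $V$ be bounded and $U\subset\R$ be an interval. Suppose that $\log\norm{T_n}/\log n\to+\infty$ for almost every $E\in U$. Then for almost every $\beta$ the spectrum of $H_\beta$ in $U$ is pure point, and the corresponding eigenfunctions satisfy
\begin{equation}\label{E:decay}
\norm{T_m}^{-1}\ll|\psi(m)|+|\psi(m+1)|\ll\sum_{n\geq m}n^{40}\norm{T_n}^{-1},\qquad m\in\N.
\end{equation}
Furthermore, for any given null set, $H_\beta$ has no eigenvalue in this set for almost every $\beta$.
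\end{lemma}

\begin{proof}
Let $E$ satisfy the growth assumption and \eqref{E:monotone}, and let $v_n$ be a unit vector with $\norm{T_nv_n}=\norm{T_n}^{-1}$. Since the one-step matrices are bounded, the angle between the lines spanned by $v_n$ and $v_{n+1}$ is $O(\norm{T_n}^{-2})$. So these lines converge to the line spanned by some unit vector $v$, and
$$
\norm{T_m}^{-1}\leq\norm{T_mv}\ll\norm{T_m}^{-1}+\norm{T_m}\sum_{n\geq m}\norm{T_n}^{-2}\ll\sum_{n\geq m}n^{40}\norm{T_n}^{-1}.
$$
Hence, there is a solution that satisfies \eqref{E:decay} and decays faster than every power. Since the Wronskian is constant, every linearly independent solution grows faster than every power.

Let $\mu_\beta$ be the spectral measure of $H_\beta$ and the cyclic vector $\delta_1$. The spectral averaging formula \cite{SW86} states that $\int\mu_\beta(Z)\,d\beta=|Z|$ for every Borel set $Z$. This proves the last claim. It also shows that, for almost every $\beta$, the preceding paragraph applies to $\mu_\beta$-almost every $E\in U$. For $\mu_\beta$-almost every $E$, the solution that satisfies the boundary condition is polynomially bounded, so it must be the decaying one. Hence, the restriction of $\mu_\beta$ to $U$ is carried by eigenvalues.
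\end{proof}

\subsection{Gaps of the almost Mathieu operator}
Let $H_{\omega,\theta}$ be the operator on $\ell^2(\Z)$ with potential $\lambda\cos(2\pi(\omega n+\theta))$, and let $\CN(\omega,E)$ be its integrated density of states, averaged over $\theta$. The function $\CN$ is jointly continuous and satisfies $\CN(\omega,-E)=1-\CN(\omega,E)$. The support of $d\CN(\omega,\cdot)$ is the union $\Sigma_\omega$ of the spectra of the operators $H_{\omega,\theta}$, $\theta\in\T$. We will use the following special case of the solution of the non-critical dry ten martini problem.

\begin{theorem}[Avila, You, Zhou \cite{AYZ23}]\label{T:AYZ}
If $0<|\lambda|<2$ and $\omega\in(0,1)$ is irrational, then there exists $E'\notin\Sigma_\omega$ with $\CN(\omega,E')=\omega$.
\end{theorem}

\begin{lemma}\label{L:gaps}
Let $\lambda\neq0$. For all but countably many $E\in\R$ there exist $\omega,\theta$ such that $E$ is not in the spectrum of $H_{\omega,\theta}$.
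\end{lemma}

\begin{proof}
If $|\lambda|\geq2$, then the spectra of the two constant potentials $\pm\lambda$ have at most the point $0$ in common. So let $|\lambda|<2$, and suppose that $E\in\Sigma_\omega$ for all $\omega$. By symmetry we can assume that $E\leq0$.

For each $\omega$, at most two points of $\Sigma_\omega$ solve $\CN(\omega,\cdot)=\omega$. After discarding countably many energies, we can therefore assume that $\CN(\omega,E)\neq\omega$ for all rational $\omega\in[0,\frac12]$. In particular, $\CN(0,E)>0$ and $\CN(\frac12,E)<\frac12$. Let
$$
\omega_*:=\sup\{\omega\in[0,\tfrac12]\colon\CN(\omega,E)>\omega\}.
$$
Then $\CN(\omega_*,E)=\omega_*$, so $\omega_*$ is irrational, and $\CN(\omega,E)-\omega$ takes both signs in every neighborhood of $\omega_*$.

Let $E'$ be given by Theorem~\ref{T:AYZ} for $\omega_*$. Uniform hyperbolicity is an open condition, and the integers in the gap label are locally constant. Hence, $\CN(\omega,E')=\omega$ for all $\omega$ near $\omega_*$. Since $\CN$ is monotone in the energy, $\CN(\omega,E)-\omega$ cannot change sign near $\omega_*$, a contradiction.
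\end{proof}

\section{Background on Hardy fields and their Furstenberg systems}\label{S:Hardy}

A \emph{Hardy field} is a field of germs at $+\infty$ of real valued functions that is closed under differentiation. If $a$ is as in Theorem~\ref{T:Main}, then repeated use of l'Hospital's rule shows that for every $j\geq0$ the ratio $t^ja^{(j)}(t)/a(t)$ has a finite non-zero limit. Moreover, each $|a^{(j)}|$ varies by a bounded factor on the intervals $[N,3N]$.

The Furstenberg system of the sequence $(a(n))$ on $\T$ is $\T^{d+1}$ with the Haar measure and the transformation $S$. Explicitly, we have the following.

\begin{theorem}[Frantzikinakis {\cite[Theorem~1.1 and Section~4]{Fr22}}]\label{T:Fr}
Let $a$ be a Hardy field function with $t^d\log t\prec a(t)\prec t^{d+1}$. Then for every $\ell\in\N$ and $G\in C(\T^\ell)$ we have
$$
\lim_{N\to\infty}\frac1N\sum_{n=1}^NG\big(a(n),\ldots,a(n+\ell-1)\big)=\int_{\T^{d+1}}G\big(P_y(0),\ldots,P_y(\ell-1)\big)\,dy.
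$$
\end{theorem}

We will need a version with a power saving. The proof follows the same route, with van der Corput's estimates in place of qualitative equidistribution.

\begin{lemma}\label{L:model}
Let $a$ be as in Theorem~\ref{T:Main}. There exists $\delta=\delta(d,\varepsilon)>0$ with the following property. Let $\ell,q\leq N^\delta$, let $Q\subset[N,2N]$ be an arithmetic progression with step $q$, and let $G\colon\T^\ell\to\C$ be bounded by $1$ and $N^\delta$-Lipschitz in the maximum metric. Then
$$
\sum_{n\in Q}G\big(a(n),\ldots,a(n+\ell-1)\big)=|Q|\int_{\T^{d+1}}G\big(P_y(0),\ldots,P_y(\ell-1)\big)\,dy+O(N^{1-\delta}/q).
$$
\end{lemma}

\begin{proof}
Let $\Delta a(t):=a(t+1)-a(t)$ and $y(n):=(\Delta^da(n),\ldots,\Delta a(n),a(n))\in\T^{d+1}$. By Newton's interpolation formula,
\begin{equation}\label{E:Newton}
a(n+h)=P_{y(n)}(h)+O(h^{d+1}N^{-\varepsilon})\pmod 1,\qquad n\in[N,2N],\ 0\leq h\leq N.
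\end{equation}

Let $\delta'>0$ be small in terms of $d$ and $\varepsilon$, and let $q\leq N^{\delta'}$. Consider $g:=\sum_{i=0}^dm_i\Delta^ia$, where the $m_i$ are integers, not all zero, with $|m_i|\leq N^{\delta'}$. Let $i$ be the smallest index with $m_i\neq0$, and $j:=d+1-i$. On $[N,2N]$ the function $|g^{(j)}|$ is monotone and comparable to $|m_ia^{(d+1)}(N)|$. Hence, on the relevant range, the $j$-th derivative of $x\mapsto g(\min Q+qx)$ is comparable to a number between $N^{\varepsilon-1}$ and $N^{-\varepsilon/2}$. The Kusmin--Landau inequality for $j=1$, and van der Corput's $j$-th derivative test for $j\geq2$ (see \cite[Chapter~2]{GK91}), now give
$$
\sum_{n\in Q}e(g(n))\ll N^{1-\delta'}/q.
$$

The function $y\mapsto G(P_y(0),\ldots,P_y(\ell-1))$ has Lipschitz constant $O(N^{(d+1)\delta})$. We approximate it by its Fej\'er mean of degree $N^{\delta'/(2d+2)}$, and use the previous estimate together with \eqref{E:Newton}. This gives the claim if $\delta$ is small enough in terms of $\delta'$.
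\end{proof}

\section{Proof of results concerning non-decaying potentials}

In this section $V$ is as in Theorem~\ref{T:Main}. Part~(i) of the theorem is the combination of Propositions~\ref{P:exists} and \ref{P:positive} below. Part~(ii) follows from Part~(i) and Lemma~\ref{L:criterion}, since both sides of \eqref{E:decay} are then $e^{-mL(E)+o(m)}$.

\subsection{Existence of the Lyapunov exponent}

\begin{proposition}\label{P:exists}
For almost every $E$ we have $\lim_{n\to\infty}\frac1n\log\norm{T_n}=L(E)$.
\end{proposition}

\begin{proof}
We split $[1,n]$ into blocks of fixed length $\ell$ and apply Lemma~\ref{L:model}. This gives
$$
\limsup_{n\to\infty}\frac1n\log\norm{T_n}\leq\frac1\ell\int\log\norm{T_\ell^y}\,dy.
$$
Hence, the upper limit is at most $L(E)$ for every $E$.

For the lower bound, let $\CN_N$ be the normalized eigenvalue counting function of $H_{[1,N]}$. Let $\CN_\infty$ be the integrated density of states of the potentials $\lambda\cos(2\pi P_y(n))$, averaged over $y$. Integrating the Thouless formula over the ergodic components of $S$, we get
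$$
L(E)=\int\log|E-x|\,d\CN_\infty(x).
$$

Let $\phi\colon\R\to\R$ be $1$-Lipschitz with $\phi(0)=0$. Splitting an interval in two is a perturbation of rank two, so it changes $\tr\phi(H_I)$ by $O(1)$. By Weyl's inequality, $|I|^{-1}\tr\phi(H_I)$ is a bounded, $O(1)$-Lipschitz function of the phases $(a(n))_{n\in I}$. We cut $[N,N']$, where $N'\leq2N$, into blocks of length $\ell:=[N^\delta]$, and apply Lemma~\ref{L:model} with $q:=\ell$. We get, uniformly in $\phi$,
$$
\tr\phi(H_{[N,N']})=(N'-N)\int\phi\,d\CN_\infty+O(N^{1-\delta}).
$$
Summing over dyadic ranges and using duality, we obtain $\norm{\CN_N-\CN_\infty}_{L^1(\R)}\ll N^{-\delta}$. Since $|\CN_N-\CN_\infty|\leq1$, the square of the $L^2$ norm obeys the same bound.

The function
$$
\frac1N\log|\det(E-H_{[1,N]})|-L(E)=\int\log|E-x|\,d(\CN_N-\CN_\infty)(x)
$$
is a constant multiple of the Hilbert transform of $\CN_N-\CN_\infty$. So the square of its $L^2$ norm is $O(N^{-\delta})$, and it converges to $0$ almost everywhere along $N=j^b$, where $b>1/\delta$ is an integer. The determinant is an entry of $T_N$, so we get the needed lower bound along this subsequence. Since $\log\norm{T_{n+1}}-\log\norm{T_n}$ is bounded and $(j+1)^b/j^b\to1$, the lower bound holds along all integers.
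\end{proof}

\subsection{Positivity of the Lyapunov exponent}

\begin{proposition}\label{P:positive}
For almost every $E$ we have $L(E)>0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:gaps}, it suffices to prove this on a bounded interval $U$ whose distance from the spectrum of some $H_{\omega,\theta}$ is $2\eta>0$. Let $Z:=\{E\in U\colon L(E)=0\}$ and $\ell\in\N$. We say that $[m,m+2\ell]$ is a \emph{barrier} if
$$
|V(m+h)-\lambda\cos(2\pi(\omega h+\theta))|<\eta,\qquad h=0,\ldots,2\ell.
$$

We first estimate the transfer matrices on a barrier. There, $V$ agrees with the potential of an operator $H'$ on $\ell^2(\Z)$ whose spectrum has distance at least $\eta$ from $U$. For $E\in U$ let $u:=(H'-E)^{-1}\delta_{m+\ell}$. By the Combes--Thomas estimate, $|u(n)|\ll e^{-c|n-m-\ell|}$. Also, $u$ solves the eigenvalue equation on both sides of $m+\ell$, and one of the numbers $u(m+\ell)$, $u(m+\ell\pm1)$ is bounded away from zero. Since transfer matrices have determinant one, it follows that
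\begin{equation}\label{E:barrier}
\log\norm{T_{[m,m+\ell-1]}}+\log\norm{T_{[m+\ell+1,m+2\ell]}}\geq c\ell-C,\qquad E\in U.
\end{equation}
Here and below, $c$ and $C$ are positive constants that do not depend on $\ell$.

For $y:=(0,\ldots,0,\omega,\theta)$ we have $P_y(h)=\omega h+\theta$. The Haar measure has full support, so by Theorem~\ref{T:Fr} barriers occur with positive lower density. Hence, there exists $p=p(\ell)>0$ such that for all large $N$ the interval $[1,N]$ contains $r\geq pN$ disjoint barriers.

We partition $[1,N]$ into at most $4r+1$ intervals, which include the $2r$ intervals that appear in \eqref{E:barrier}. The integrand in \eqref{E:junction} is non-negative, so repeated use of this estimate gives
$$
r\,(c\ell-C)\,|Z|\leq Cr+\int_Z\log\norm{T_N}\,dE.
$$
By Proposition~\ref{P:exists} and the bounded convergence theorem, the last integral is $o(N)$. We divide by $r$ and let $N\to\infty$, to get $(c\ell-C)|Z|\leq C$. Since $\ell$ is arbitrary, $|Z|=0$.
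\end{proof}

\section{Proof of results concerning decaying potentials}

In this section $V$ is as in Theorem~\ref{T:Decay}. In case~(i) we fix a compact interval of non-zero values of $\alpha$, and let $\E_\alpha$ denote the average over this interval. In case~(ii) the number $\alpha$ is fixed, and $\E_\alpha$ can be ignored. We let $\delta$ be given by Lemma~\ref{L:model} for $a(t):=\alpha t^\rho+\theta$; it depends only on $\rho$, and we set $\gamma_0:=\delta/2$. We also fix compact intervals $U,U'\subset(-2,2)$ with $U$ in the interior of $U'$. Implicit constants may depend on all these data. Throughout, $N$ is a large power of $2$.

For $E\in(-2,2)$ we write
$$
E=2\cos k,\quad k\in(0,\pi),\qquad z:=e^{2ik},\qquad s:=\frac1{2\sin k}.
$$
Given a solution $\psi$, define $x_n,x_n'$ by $\psi(m)=x_ne^{-ikm}+x_n'e^{ikm}$ for $m=n-1,n$. The vector $(x_n,x'_n)$ is then propagated by the matrices
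$$
G_n:=\begin{pmatrix}1-isV(n)&-isV(n)z^n\\ isV(n)\bar z^n&1+isV(n)\end{pmatrix}.
$$
Their product over an interval $J$ has the form
$$
G_J=\begin{pmatrix}A_J&B_J\\ \overline{B_J}&\overline{A_J}\end{pmatrix},\qquad |A_J|^2-|B_J|^2=1.
$$
We have $|A_J|\leq\norm{G_J}\leq2|A_J|$, and $\norm{T_J}\gg|A_J|$ on $U'$. We let
$$
X_J:=\log|A_J|\geq0,\qquad \widehat V_J(z):=\sum_{n\in J}V(n)z^n,\qquad W_J:=s\,\widehat V_J(z).
$$

\subsection{Proof of Theorem~\ref{T:Decay}}
The theorem will follow from the next result. Its first part gives growth on average over short intervals of energies. Its second part shows that this average cannot come from a small set of energies.

\begin{proposition}\label{P:key}
Let $F_N:=N^{2\gamma-1}X_{[N,2N)}$ and $c_0:=\lambda^2/64$.
\begin{enumerate}[(i)]
\item There exists $\delta_1>0$ such that for every $\alpha\neq0$ and every smooth $\phi\geq0$ supported in $U'$
$$
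\int\phi\,F_N\,dE\geq2c_0\int\phi\,dE-O_\alpha\big(\norm{\phi}_{C^3}N^{-\delta_1}\big).
$$
\item For $4\leq M\leq\log N$ we have
$$
\E_\alpha\int_{U'}(F_N-M)_+\,dE\ll M^{-1/2}.
$$
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:Decay} assuming Proposition~\ref{P:key}]
Fix an integer $b\geq\max\{2,7/\delta_1\}$ and let $N_i:=2^{b^i}$. For large $m\in\N$ let $r:=2^m$ and $M:=r^{2/3}$. For fixed $\alpha$, define
$$
Z_r:=U,\qquad Z_{i+1}:=\{E\in Z_i\colon F_{N_i}\leq c_0\},\qquad r\leq i<2r.
$$
The function $|A_{[N,2N)}|^2$ is a rational function of $e^{ik}$ of degree $O(N)$. Hence, $Z_i$ is a union of $O(N_{i-1})$ intervals.

Let $\eta:=N_{i-1}^{-2}$. We choose a smooth $\phi$ with ${\bf 1}_{Z_i}\leq\phi\leq1$ and $\norm{\phi}_{C^3}\ll\eta^{-3}$ that is supported in the $\eta$-neighborhood of $Z_i$. With $u_i:=\int_{U'}(F_{N_i}-M)_+\,dE$, Part~(i) of the proposition gives
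$$
2c_0|Z_i|-O_\alpha(N_{i-1}^{-1})\leq\int\phi\,F_{N_i}\,dE\leq c_0|Z_i|+M\big(|Z_i|-|Z_{i+1}|\big)+O(MN_{i-1}^{-1})+u_i.
$$
We sum over $r\leq i<2r$ and use that the sets $Z_i$ decrease. This gives
$$
c_0|Z_{2r}|\leq\frac{4M+O_\alpha(1)}r+\frac1r\sum_{r\leq i<2r}u_i.
$$
The first term is $O_\alpha(2^{-m/3})$. By Part~(ii) of the proposition, the average over $\alpha$ of the second term is $O(2^{-m/3})$.

Hence, for almost every $\alpha$ in case~(i), and for the given $\alpha$ in case~(ii), the measures $|Z_{2r}|$ are summable in $m$. By the Borel--Cantelli lemma, for almost every $E\in U$ and all large $m$ there exists $i\in[2^m,2^{m+1})$ such that
\begin{equation}\label{E:block}
\log\norm{T_{[N_i,2N_i)}}\geq c_0N_i^{1-2\gamma}-O(1).
\end{equation}

Now let $n$ be large, and let $m$ be the largest integer with $N_{2^{m+1}}\leq n$. The corresponding index $i$ satisfies $2N_i\leq n$ and $\log_2n\leq(\log_2N_i)^4$. Combining \eqref{E:block} with \eqref{E:monotone}, we deduce that $\log\norm{T_n}/\log n\to+\infty$ for almost every $E\in U$.

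We exhaust $(-2,2)$ by intervals $U$ and apply Lemma~\ref{L:criterion}. Outside $[-2,2]$ the spectrum is discrete and the eigenfunctions decay exponentially, because $V(n)\to0$. This completes the proof.
\end{proof}

\subsection{A sum rule}
We use a local, approximate sum rule of the type that underlies \cite{DK99,KS03}.

\begin{lemma}\label{L:sumrule}
Let $\phi$ be smooth and supported in a fixed compact subset of $(-2,2)$. Then for every finite interval $J$ we have
$$
\int\phi\cdot\big(X_J-\tfrac12|W_J|^2\big)\,dE\ll\norm{\phi}_{C^3}\sum_{n\in J}|V(n)|^3.
$$
\end{lemma}

\begin{proof}
Let $H^0$ be the operator on $\ell^2(\Z)$ with zero potential, and let $V_J:=V\cdot{\bf 1}_J$. For $u\in[0,1]$, let $g(u)$ be the value of $\int\phi X_J\,dE$ for the potential $uV_J$. By the Jost--Pais formula, $A_J$ is the boundary value of the perturbation determinant $\det(1+V_J(H^0-E)^{-1})$. Hence,
$$
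g(u)=\tr\big(\Phi(H^0+uV_J)-\Phi(H^0)\big),\qquad\Phi(x):=\int\phi(E)\log|x-E|\,dE.
$$

We can multiply $\Phi$ by a fixed smooth cutoff that equals $1$ on all the spectra involved. Since $\Phi'$ is a multiple of the Hilbert transform of $\phi$, we then have $\int|\xi|^3|\widehat\Phi(\xi)|\,d\xi\ll\norm{\phi}_{C^3}$. By Duhamel's formula and H\"older's inequality for Schatten norms,
$$
\Big|\frac{d^3}{du^3}\tr\big(e^{i\xi(H^0+uV_J)}-e^{i\xi H^0}\big)\Big|\leq|\xi|^3\sum_{n\in J}|V(n)|^3.
$$
Therefore, $g'''(u)\ll\norm{\phi}_{C^3}\sum_{n\in J}|V(n)|^3$.

On the other hand, for the potential $uV_J$ we have $B_J=-iuW_J+O_J(u^2)$ and $|A_J|^2=1+|B_J|^2$. So $g(0)=g'(0)=0$ and $g''(0)=\int\phi|W_J|^2\,dE$. The claim follows from Taylor's formula.
\end{proof}

\begin{proof}[Proof of Part~(i) of Proposition~\ref{P:key}]
Let $J:=[N,2N)$. We have
$$
\int\phi|W_J|^2\,dE=\sum_{h\in\Z}c(h)\sum_{n,n+h\in J}V(n)V(n+h),\qquad c(h):=\int\phi\,s^2z^h\,dE.
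$$
Here $c(0)\geq\frac14\int\phi\,dE$, and $c(h)\ll\norm{\phi}_{C^3}|h|^{-3}$ for $h\neq0$.

Since $d=[\rho]\geq1$, the variables $P_y(0)$ and $P_y(h)$ are independent and uniformly distributed when $h\neq0$. By Lemma~\ref{L:model} and partial summation, the inner sum is therefore $O_\alpha(N^{1-2\gamma-\delta})$ for $0<|h|\leq N^\delta-1$. For $h=0$ it equals $\frac{\lambda^2}2\sum_{n\in J}n^{-2\gamma}$, which is at least $\frac{\lambda^2}4N^{1-2\gamma}$, up to the same error. For the remaining $h$ we use the trivial bound $O(N^{1-2\gamma})$. Finally, we apply Lemma~\ref{L:sumrule}, whose error term is $O(\norm{\phi}_{C^3}N^{1-3\gamma})$. This gives the claim with $\delta_1:=\min\{\delta,\gamma\}$.
\end{proof}

\subsection{Moments on short intervals}
An interval is \emph{dyadic} if it has the form $[j\ell,(j+1)\ell)$, where $j\in\Z$ and $\ell$ is a power of $2$. For such $\ell$ we let
$$
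\epsilon_\ell:=\ell N^{-2\gamma},
$$
and we denote with $\E_{\alpha,\ell}$ the average over $\alpha$ and over the dyadic intervals $J\subset[N,2N)$ of length $\ell$. Integrals in $z$ are taken with respect to the normalized measure on the unit circle. By Parseval's identity, $\int|\widehat V_J|^2\,dz\ll\epsilon_\ell$.

\begin{lemma}\label{L:moments}
There exists $\delta_2\in(0,1)$ such that for all $\ell\leq N^{2\gamma}$ and $h\leq\ell$ we have
$$
\E_{\alpha,\ell}\Big|\sum_{0\leq j<h}V(\min J+j)\Big|^2\ll\epsilon_\ell,\qquad
\E_{\alpha,\ell}\int|\widehat V_J|^4\,dz\ll\epsilon_\ell^2+\epsilon_\ell N^{-\delta_2}.
$$
\end{lemma}

\begin{proof}
By the triangle inequality, we can replace $V(n)$ with $n^{-\gamma}e(\alpha n^\rho)$. The integral of the fourth power is then a sum over quadruples in $J$ with $n_1+n_2=n_3+n_4$.

In case~(i), we majorize the average over $\alpha$ using a non-negative function whose Fourier transform is supported in $[-1,1]$. The first estimate follows, since the numbers $n^\rho$ are $1$-separated. For the second, write the quadruple as $(n,n+h_1+h_2,n+h_1,n+h_2)$. Then
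$$
|n_1^\rho+n_2^\rho-n_3^\rho-n_4^\rho|\gg|h_1h_2|N^{\rho-2}.
$$
So only $O(\ell^2+\ell N^{2-\rho}\log N)$ quadruples contribute, and each contributes $O(N^{-4\gamma})$. This suffices, because $2-\rho-2\gamma<0$.

In case~(ii), we have $\ell\leq N^\delta$ and $d=[\rho]\geq2$. We average over the left endpoint of $J$ using Lemma~\ref{L:model} and partial summation. The integral
$$
\int e\big(P_y(h_1)+P_y(h_2)-P_y(h_3)-P_y(h_4)\big)\,dy
$$
vanishes unless $h_1^i+h_2^i=h_3^i+h_4^i$ for $i=1,2$, that is, unless $\{h_1,h_2\}=\{h_3,h_4\}$. So the fourth moment is $O(N^{-4\gamma}(\ell^2+\ell^3N^{-\delta}))=O(\epsilon_\ell^2)$. In the same way, the second moment is $O(N^{-2\gamma}(\ell+\ell^2N^{-\delta}))=O(\epsilon_\ell)$.
\end{proof}

\subsection{A second order expansion}
The next lemma is a discrete form of a basic estimate from the theory of rough paths (compare \cite{Da08}). For $|b|<1$ we let
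$$
\sigma(b):=\begin{pmatrix}0&b\\ \bar b&0\end{pmatrix},\qquad \mathcal M(b):=\frac{\id+\sigma(b)}{\sqrt{1-|b|^2}}.
$$

\begin{lemma}\label{L:rough}
For every $\kappa>0$ there exists $c_1\in(0,1)$ with the following property. Let $I$ be a dyadic interval, and let $|b_n|\leq\frac12$ for $n\in I$. For $J\subset I$ let
$$
w_J:=\sum_{n\in J}b_n,\qquad q_J:=\frac12\sum_{n\in J}|b_n|^2+\sum_{m,n\in J,\,m<n}b_n\overline{b_m},
$$
and let
$$
D_I:=\sum_{J\subset I\text{ dyadic}}\Big(\frac{|I|}{|J|}\Big)^\kappa|q_J|^{3/2}.
$$
If $D_I\leq c_1$, then the upper left entry $A$ of $\mathcal M(b_{\max I})\cdots\mathcal M(b_{\min I})$ satisfies
$$
\log|A|=\re q_I+O_\kappa(D_I).
$$
\end{lemma}

\begin{proof}
Let $Y_J:=\sigma(w_J)+\diag(q_J,\overline{q_J})$, and write the product over $J$ as $\id+Y_J+\mathcal E_J$. Note that $|w_J|^2=2\re q_J$, so $\norm{Y_J}\ll D_J^{1/3}$. We claim that $\norm{\mathcal E_J}\leq C_2D_J$ for all dyadic $J\subset I$, where $C_2$ depends only on $\kappa$. This is clear if $|J|=1$.

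Let $J',J''$ be the left and right halves of $J$. Then
\begin{equation}\label{E:Chen}
q_J=q_{J'}+q_{J''}+w_{J''}\overline{w_{J'}},
\end{equation}
and consequently
$$
\mathcal E_J=\big(Y_{J''}Y_{J'}-\sigma(w_{J''})\sigma(w_{J'})\big)+\mathcal E_{J''}(\id+Y_{J'}+\mathcal E_{J'})+(\id+Y_{J''})\mathcal E_{J'}.
$$
The first term has norm at most $C_1(D_{J'}+D_{J''})$ for some absolute constant $C_1$. If the claim holds for $J'$ and $J''$, we get
$$
\norm{\mathcal E_J}\leq\Big(C_1+C_2\big(1+O(c_1^{1/3})+C_2c_1\big)\Big)(D_{J'}+D_{J''}).
$$
Since $D_J\geq2^\kappa(D_{J'}+D_{J''})$, the claim holds for $J$, provided that we first choose $C_2$ large and then $c_1$ small.

It follows that $A=1+q_I+O_\kappa(D_I)$. Since $|q_I|^2\leq D_I$, this proves the lemma.
\end{proof}

The matrices $G_n$ also have a diagonal part of first order. It depends on the energy only through $s$, so averaging over $E$ produces no cancellation in it. The point of the next argument is that a second moment is enough to control this part.

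We fix a smooth $\phi_0\geq{\bf 1}_{U'}$ with compact support in $(-2,2)$. For a family of functions $f=(f_J)$ we let
$$
\norm{f}_{p,\ell}:=\Big(\E_{\alpha,\ell}\int|f_J|^p\,\phi_0\,dE\Big)^{1/p}.
$$

\begin{lemma}\label{L:short}
If $1/\log N\leq\epsilon_\ell\leq1$, then $\norm{X-\frac12|W|^2}_{1,\ell}\ll\epsilon_\ell^{3/2}$.
\end{lemma}

\begin{proof}
Let $I\subset[N,2N)$ be a dyadic interval of length $\ell$, and let $\vartheta_n:=\arctan(sV(n))$. Then
$$
G_n=\diag(e^{-i\vartheta_n},e^{i\vartheta_n})\,\mathcal M\Big(\frac{-isV(n)z^n}{1-isV(n)}\Big).
$$
Moving all the diagonal factors to the left, we see that $|A_I|=|A|$, where $A$ is as in Lemma~\ref{L:rough} for
$$
b_n:=\frac{-isV(n)z^n}{1-isV(n)}\,e^{2i\Theta_n},\qquad\Theta_n:=\sum_{m\in I,\,m<n}\vartheta_m.
$$
We will compare $w_J$ with $W_J$, and $q_J$ with
$$
p_J:=\frac{s^2}2\sum_{n\in J}V(n)^2+s^2\sum_{m,n\in J,\,m<n}V(n)V(m)z^{n-m}.
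$$
Note that $\re p_J=\frac12|W_J|^2$. Below, $\ell'$ ranges over the powers of $2$ up to $\ell$.

We first treat $w_J$. We have $w_J=-ie^{2i\Theta_{\min J}}(W_J+R_J)$, where
$$
R_J:=s\sum_{n\in J}V(n)z^n\big(g_{J,n}(s)-1\big),\qquad
g_{J,n}(\tau):=\frac{\exp\big(2i\sum_{m\in J,\,m<n}\arctan(\tau V(m))\big)}{1-i\tau V(n)}.
$$
Since $|J|N^{-3\gamma}\leq N^{-\gamma}$, for bounded $\tau$ we have
$$
g_{J,n}(0)=1,\qquad g'_{J,n}(\tau)\ll\Big|\sum_{m\in J,\,m<n}V(m)\Big|+N^{-\gamma}.
$$
Let $s_0$ be the maximum of $s$ on the support of $\phi_0$. There we have
$$
|R_J|\leq s_0\int_0^{s_0}\Big|\sum_{n\in J}V(n)g'_{J,n}(\tau)z^n\Big|\,d\tau.
$$
We use Minkowski's inequality, then Parseval's identity in $z$ for fixed $\tau$, and then the first estimate of Lemma~\ref{L:moments}. This gives
\begin{equation}\label{E:R}
\norm{R}_{2,\ell'}\ll\epsilon_{\ell'}.
\end{equation}

Next, we treat $q_J$. If $J',J''$ are the halves of $J$, then
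$$
w_{J''}\overline{w_{J'}}=(W_{J''}+R_J-R_{J'})\overline{(W_{J'}+R_{J'})}.
$$
The family $p$ satisfies \eqref{E:Chen} with $W$ in place of $w$. By \eqref{E:R} and the Cauchy--Schwarz inequality, it follows that
$$
\norm{q-p}_{1,\ell'}\leq2\norm{q-p}_{1,\ell'/2}+O(\epsilon_{\ell'}^{3/2}).
$$
For intervals of length one we have $q_J-p_J\ll N^{-4\gamma}$. Hence,
\begin{equation}\label{E:qp}
\norm{q-p}_{1,\ell'}\ll\epsilon_{\ell'}^{3/2}.
\end{equation}

We now estimate $D_I$. Up to the factor $s^2$ and the halving of the constant term, $p_J$ is the analytic part of the trigonometric polynomial $|\widehat V_J|^2$. By the theorem of M.~Riesz, the Cauchy--Schwarz inequality, and Lemma~\ref{L:moments}, we get
$$
\norm{p}_{3/2,\ell'}^{3/2}\ll\E_{\alpha,\ell'}\int|\widehat V_J|^3\,dz\ll\epsilon_{\ell'}^{3/2}+\epsilon_{\ell'}N^{-\delta_2/2}.
$$
We combine this with \eqref{E:qp} and the inequality $\min\{1,|q_J|^{3/2}\}\ll|p_J|^{3/2}+|q_J-p_J|$. With $\kappa:=\delta_2/4$, we obtain
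\begin{equation}\label{E:D}
\norm{\min\{1,D\}}_{1,\ell}\ll\sum_{\ell'\leq\ell}\Big(\frac\ell{\ell'}\Big)^{1+\kappa}\big(\epsilon_{\ell'}^{3/2}+\epsilon_{\ell'}N^{-\delta_2/2}\big)\ll\epsilon_\ell^{3/2}.
\end{equation}
In the last step we used that $\epsilon_\ell\geq1/\log N$.

Finally, let $f_I:=\frac12|W_I|^2-X_I$. On the set where $D_I\leq c_1$, Lemma~\ref{L:rough} gives $f_I\ll D_I+|q_I-p_I|$. By \eqref{E:qp} and \eqref{E:D}, this set contributes $O(\epsilon_\ell^{3/2})$ to $\norm{f_+}_{1,\ell}$. The complementary set has measure $O(\epsilon_\ell^{3/2})$ by \eqref{E:D}, and on it we use that $f_I\leq\frac12|W_I|^2$. Since $\norm{W}_{4,\ell}^2\ll\epsilon_\ell$ by Lemma~\ref{L:moments}, its contribution is $O(\epsilon_\ell^{7/4})$. Hence, $\norm{f_+}_{1,\ell}\ll\epsilon_\ell^{3/2}$.

Lemma~\ref{L:sumrule} gives $\int f_I\,\phi_0\,dE\ll\epsilon_\ell N^{-\gamma}$. Since $|f|=2f_+-f$, the lemma follows.
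\end{proof}

\begin{proof}[Proof of Part~(ii) of Proposition~\ref{P:key}]
Choose a power of two $\ell$ with $2/M\leq\epsilon_\ell<4/M$. We partition $[N,2N)$ into dyadic intervals $J$ of length $\ell$, and let $\E_J$ denote the average over them. There are $N^{1-2\gamma}/\epsilon_\ell$ such intervals, and $\log\norm{G_J}\leq X_J+\log2$. So, by submultiplicativity,
$$
F_N\leq\frac{\log2}{\epsilon_\ell}+\frac{\E_JX_J}{\epsilon_\ell}\leq\frac M2+f_1+f_2,
$$
where
$$
f_1:=\frac{\E_J|W_J|^2}{2\epsilon_\ell},\qquad f_2:=\frac{\E_J\big|X_J-\frac12|W_J|^2\big|}{\epsilon_\ell}.
$$
By Lemma~\ref{L:moments} we have $\E_\alpha\int_{U'}f_1^2\,dE\ll1$, and by Lemma~\ref{L:short} we have $\E_\alpha\int_{U'}f_2\,dE\ll M^{-1/2}$. Since $(F_N-M)_+\leq f_1^2/M+f_2$, the asserted estimate follows. This completes the proof of Proposition~\ref{P:key}, and hence of Theorem~\ref{T:Decay}.
\end{proof}

\begin{thebibliography}{99}

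\bibitem{AYZ23} A.~Avila, J.~You, Q.~Zhou. Dry ten martini problem in the non-critical case. arXiv:2306.16254.

\bibitem{Bo00} J.~Bourgain. Positive Lyapounov exponents for most energies. In \emph{Geometric aspects of functional analysis}, Lecture Notes in Math. \textbf{1745}, Springer, 2000, 37--66.

\bibitem{BF92} N.~Brenner, S.~Fishman. Pseudo-randomness and localization. \emph{Nonlinearity} \textbf{5} (1992), 211--235.

\bibitem{DF22} D.~Damanik, J.~Fillman. \emph{One-dimensional ergodic Schr\"odinger operators I. General theory}. Amer. Math. Soc., 2022.

\bibitem{DS26} D.~Damanik, N.~Strungaru. Pseudorandomness and diffraction. arXiv:2608.28917.

\bibitem{Da08} A.~Davie. Differential equations driven by rough paths: an approach via discrete approximation. \emph{Appl. Math. Res. Express} (2008), abm009.

\bibitem{DK99} P.~Deift, R.~Killip. On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials. \emph{Comm. Math. Phys.} \textbf{203} (1999), 341--347.

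\bibitem{DMS94} R.~del Rio, N.~Makarov, B.~Simon. Operators with singular continuous spectrum II. Rank one operators. \emph{Comm. Math. Phys.} \textbf{165} (1994), 59--67.

\bibitem{DSS85} F.~Delyon, B.~Simon, B.~Souillard. From power pure point to continuous spectrum in disordered systems. \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} \textbf{42} (1985), 283--309.

\bibitem{Fr22} N.~Frantzikinakis. Furstenberg systems of Hardy field sequences and applications. \emph{J. Anal. Math.} \textbf{147} (2022), 333--372.

\bibitem{Go94} A.~Gordon. Pure point spectrum under 1-parameter perturbations and instability of Anderson localization. \emph{Comm. Math. Phys.} \textbf{164} (1994), 489--505.

\bibitem{GK91} S.~Graham, G.~Kolesnik. \emph{Van der Corput's method of exponential sums}. Cambridge Univ. Press, 1991.

\bibitem{GF88} M.~Griniasty, S.~Fishman. Localization by pseudorandom potentials in one dimension. \emph{Phys. Rev. Lett.} \textbf{60} (1988), 1334--1337.

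\bibitem{KS03} R.~Killip, B.~Simon. Sum rules for Jacobi matrices and their applications to spectral theory. \emph{Ann. of Math.} \textbf{158} (2003), 253--321.

\bibitem{KMP90} W.~Kirsch, S.~Molchanov, L.~Pastur. One-dimensional Schr\"odinger operator with unbounded potential: the pure point spectrum. \emph{Funct. Anal. Appl.} \textbf{24} (1990), 176--186.

\bibitem{KLS98} A.~Kiselev, Y.~Last, B.~Simon. Modified Pr\"ufer and EFGP transforms and the spectral analysis of one-dimensional Schr\"odinger operators. \emph{Comm. Math. Phys.} \textbf{194} (1998), 1--45.

\bibitem{Kr10} H.~Kr\"uger. Probabilistic averages of Jacobi operators. \emph{Comm. Math. Phys.} \textbf{295} (2010), 853--875.

\bibitem{Kr11} H.~Kr\"uger. Schr\"odinger operators with potential $V(n)=n^{-\gamma}\cos(2\pi n^\rho)$. \emph{Contemp. Math.} \textbf{552}, Amer. Math. Soc., 2011.

\bibitem{LS99} Y.~Last, B.~Simon. Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schr\"odinger operators. \emph{Invent. Math.} \textbf{135} (1999), 329--367.

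\bibitem{SW26} Y.~Shi, L.~Wen. All coupling Anderson localization in the quantum kicked rotor model. arXiv:2611.18320.

\bibitem{SW86} B.~Simon, T.~Wolff. Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians. \emph{Comm. Pure Appl. Math.} \textbf{39} (1986), 75--90.

\bibitem{St94} G.~Stolz. Spectral theory for slowly oscillating potentials I. Jacobi matrices. \emph{Manuscripta Math.} \textbf{84} (1994), 245--260.

\bibitem{St97} G.~Stolz. Localization for Schr\"odinger operators with effective barriers. \emph{J. Funct. Anal.} \textbf{146} (1997), 416--429.

\bibitem{Th88} D.~Thouless. Localization by a potential with slowly varying period. \emph{Phys. Rev. Lett.} \textbf{61} (1988), 2141--2143.

\end{thebibliography}

\end{document}
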